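\documentclass[10pt, a4paper, reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\FF{\mathbb{F}}
\newcommand\GG{\mathbb{G}}
\newcommand\Ad{\mathbf{A}}
\newcommand\xx{\mathbf{x}}
\newcommand\vv{\mathbf{v}}
\newcommand\tS{{\widetilde S}}
\newcommand\OO{\mathcal{O}}
\newcommand\hO{\widehat{\mathcal{O}}}
\newcommand\BB{\mathcal{B}}
\newcommand\YY{\mathcal{Y}}
\newcommand\VV{\mathcal{V}}
\newcommand\Fl{\mathcal{F}}
\newcommand\Gr{\mathcal{G}}
\newcommand\Ch{\mathcal{C}}
\newcommand\Zt{\mathcal{Z}}
\newcommand\Av{\mathcal{A}}
\newcommand\N{\mathfrak{N}}
\newcommand\p{\mathfrak{p}}
\newcommand\q{\mathfrak{q}}
\newcommand\n{\mathfrak{n}}
\newcommand\dfr{\mathfrak{d}}
\newcommand\dd{\,\mathrm{d}}
\newcommand\tA[1]{\mathbf{A}_{#1}}
\newcommand\tD[1]{\mathbf{D}_{#1}}
\DeclareMathOperator{\Pic}{Pic}
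\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\begin{document}

\setcounter{tocdepth}{1}

\title[Counting points on split quartic del Pezzo surfaces]
{Counting points on split quartic del Pezzo surfaces with a power saving}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  Every split quartic del Pezzo surface over a number field, singular or smooth, satisfies Manin's conjecture with Peyre's constant and a power-saving error term.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $S \subset \PP^4_K$ be a quartic del Pezzo surface over a number field $K$, smooth or with $\mathbf{ADE}$-singularities. We write $\tS$ for its minimal desingularization, $U$ for the complement of its lines, and $H$ for an anticanonical height. When $S(K)$ is Zariski dense, Manin's conjecture \cite{FMT89, BM90}, with the constant proposed by Peyre \cite{Pey95}, says that
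\begin{equation*}
  N_{U,H}(B) := |\{\xx \in U(K) \mid H(\xx) \le B\}|
\end{equation*}
is asymptotic to $c_{S,H}B(\log B)^{\rho-1}$, where $\rho$ is the rank of $\Pic(\tS)$. The strong form of the conjecture asks for a polynomial $P_{S,H}$ of degree $\rho-1$ and a number $\delta>0$ with
\begin{equation}\label{eq:strong}
  N_{U,H}(B) = B\,P_{S,H}(\log B) + O(B^{1-\delta}).
\end{equation}

Derenthal and Frei \cite{DF14b} obtained the leading term, with the error $O(B(\log B)^4\log\log B)$, for four split singular surfaces over imaginary quadratic fields. Here we prove \eqref{eq:strong} for all split quartic del Pezzo surfaces over all number fields.

\subsection{Results}

We call $S$ \emph{split} if Galois acts trivially on $\Pic(\tS_{\overline K})$; then $\rho=6$. We identify $U$ with the complement of the negative curves on $\tS$. We allow all heights
\begin{equation}\label{eq:height}
  H(\xx) := \prod_v e^{f_v(\xx)}\max\{|x_0|_v,\dots,|x_4|_v\},
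\end{equation}
where $f_v:\tS(K_v)\to\RR$ is Lipschitz for $v\mid\infty$, locally constant for finite $v$, and zero for almost all $v$. Let $\omega_{H,v}$ be the volume of $\tS(K_v)$ for Peyre's local measure attached to $H$.

\begin{theorem}\label{thm:main}
  Let $K$ be a number field of degree $d$ and discriminant $\Delta_K$, and let $\rho_K$ be the residue of $\zeta_K$ at $1$. Let $S$ be a split quartic del Pezzo surface over $K$, and let $H$ be as in \eqref{eq:height}. There is a polynomial $P_{S,H}$ of degree $5$ such that, for $B\ge3$,
  \begin{equation*}
    N_{U,H}(B) = B\,P_{S,H}(\log B) + O_{K,S,H}(B^{1-\delta}),
  \end{equation*}
  where $\delta>0$ depends only on $d$. The leading coefficient of $P_{S,H}$ is Peyre's constant $c_{S,H}=\alpha(\tS)\tau_H$, with
  \begin{equation*}
    \alpha(\tS) := \frac1{5!}\int_{\Nef(\tS)}e^{K_\tS\cdot u}\dd u,\qquad
    \tau_H := \frac{\rho_K^6}{|\Delta_K|}\prod_{v\mid\infty}\omega_{H,v}\prod_\p\Bigl(1-\frac1{\N\p}\Bigr)^6\omega_{H,\p}.
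  \end{equation*}
  Moreover, $\Zt(s):=\sum_{\xx\in U(K)}H(\xx)^{-s}$ continues meromorphically to $\Re s>1-\delta$, and its only pole there is one of order $6$ at $s=1$.
\end{theorem}

The theorem covers the smooth surfaces and all fifteen singularity types. In particular it applies, with the Weil height, to the surfaces of \cite[Theorem 1.1]{DF14b}:
\begin{align*}
  S_1 &:& x_0x_3-x_2x_4=x_0x_1+x_1x_3+x_2^2 &= 0 && (\tA3+\tA1),\\
  S_2 &:& x_0x_1-x_2x_3=x_0x_4+x_1x_2+x_3^2 &= 0 && (\tA4),\\
  S_3 &:& x_0x_3-x_1x_4=x_0x_1+x_1x_3+x_2^2 &= 0 && (\tD4),\\
  S_4 &:& x_0x_1-x_2^2=x_3^2+x_0x_4+x_1x_2 &= 0 && (\tD5).
\end{align*}

Formula \eqref{eq:strong} is known for the three toric types \cite{BT98, CLT01} and for $S_4$, which compactifies $\GG_a^2$ \cite{CLT02}; an explicit exponent for $S_4$ over $\QQ$ is in \cite{BB07}. The leading term over $\QQ$ was found for split surfaces of types $\tD4$ \cite{DT07}, $\tA3+\tA1$ \cite{Der09}, $\tA4$ \cite{BD09}, $3\tA1$ and $\tA2+\tA1$ \cite{LB12a}, $\tA3$ \cite{LB12b, DF14a}, and $2\tA1$ with eight lines \cite{Lou12}. See also \cite{Wan23} for compactifications of $\GG_a\rtimes\GG_m$ over $\QQ$. Frei and Pieropan \cite{FP16} treated $S_1$ over every number field, with the error $O(B(\log B)^{5-1/d+\epsilon})$. For smooth quartic surfaces with a conic bundle over $\QQ$, the order of magnitude is in \cite{FLS18, BS19}, and the leading term for one nonsplit example is in \cite{BB11}.

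We do not compute $\delta$, which is very small. Our proof does not apply to nonsplit surfaces.

\subsection{Methods}

Suppose for a moment that $S$ is the blow-up of $\PP^2_\QQ$ in five distinct points, with primitive representatives $\xx_i\in\ZZ^3$. Ignoring bad primes, a rational point can be written as $\sum r_i\xx_i$, where the denominator of $r_i\in\QQ$ is the largest modulus to which the point is congruent to $\xx_i$. The vector $(r_i)$ is determined modulo the plane $W$ of linear relations among the $\xx_i$. So we have to count five-tuples of reduced fractions close to $W$.

This is an arithmetic form of Mukai's description of the Cox ring as a ring of $\GG_a^2$-invariants \cite{Muk01, CT06}. In Section~\ref{sec:torsor} we extend it to infinitely near points, using chains of lattices. Such chains are the refined parabolic structures through which Komyo, Loray and Saito \cite{KLS22} realized weak quartic del Pezzo surfaces as moduli spaces. The counting function becomes an integral over $W$ of five nested sums over primitive vectors in a plane. The coprimality conditions are removed in Section~\ref{sec:sieve}.

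Following \cite{Pey21}, we prescribe the heights with respect to all line bundles at once, by a class $u$ in the nef cone. As in \cite{Bre02, BD25}, we adapt the blow-down to $u$. We do not seek an asymptotic formula for every $u$. We only show that the normalized count is almost constant in \emph{some} direction. This is reminiscent of the homological stability used over function fields in \cite{DLTT25}, and it suffices to continue $\Zt(s)$ (Section~\ref{sec:proof}).

Away from the ray spanned by $-K_\tS$, such a direction comes from lattice point counting (Section~\ref{sec:away}). Near this ray, all five sums are too short for that. This range is negligible for the leading term, but not for \eqref{eq:strong}. We treat it in Section~\ref{sec:near} by an effective equidistribution theorem for $\SL_2$ over a possibly nonreduced algebra. Qualitative results of this kind are due to Shah \cite{Sha96}, and much deeper effective ones for other groups are in \cite{LMW22}. Our proof is a van der Corput argument in the spirit of Furstenberg \cite{Fur77} and Venkatesh \cite{Ven10}. Its only automorphic input is the spectral gap for $\SL_2$.

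\subsection{Notation}

Let $\Ad$ be the adele ring of $K$ and $K_\infty:=K\otimes\RR$. The absolute values $|\cdot|_v$ satisfy the product formula, and $|t|$ is the norm of an idele $t$. The measure $\mathrm{d}x_v$ is Lebesgue measure, twice Lebesgue measure, or the measure giving volume $1$ to the completion $\OO_\p$. On $\Ad$ we use $|\Delta_K|^{-1/2}\prod\mathrm{d}x_v$, so that $\Ad/K$ has volume $1$. Gauge forms give measures on adelic points in the same way. For a $K$-group $G$ we put $[G]:=G(K)\backslash G(\Ad)$. We write $n(w):=\left(\begin{smallmatrix}1&w\\0&1\end{smallmatrix}\right)$. On $\Pic_\RR:=\Pic(\tS)\otimes\RR$ we use the measure giving $\Pic(\tS)$ covolume $1$.

Implied constants may depend on $K$, $S$, $H$ and on auxiliary data fixed in terms of them. The positive exponents $C$ and $\delta$ may change from line to line. Unless we say otherwise, they depend only on $d$.

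\section{Passage to a universal torsor}\label{sec:torsor}

\subsection{Markings}

A \emph{marking} presents $\tS$ as the result of five successive blow-ups of $\PP^2_K$ in $K$-points. Up to automorphisms of the plane, the number of markings is absolutely bounded. Given one, let $e_1,\dots,e_5$ be the total transforms of the exceptional curves, $l$ the class of a line, and $e_0:=l-e_1-\dots-e_5$. For $u\in\Pic_\RR$ put
\begin{equation*}
  u_i:=e_i\cdot u\quad(0\le i\le5),\qquad \xi_i:=u_0+2u_i\quad(1\le i\le5).
\end{equation*}
The class $-K_\tS=3e_0+2(e_1+\dots+e_5)$ has $u_1=\dots=u_5=1$ and $\xi_1=\dots=\xi_5=0$. In general,
\begin{equation}\label{eq:deg}
  \deg u:=-K_\tS\cdot u=\xi_1+\dots+\xi_5-2u_0=\xi_1+\dots+\xi_4-\xi_5+4u_5.
\end{equation}
We use the norm given by $|u|^2:=(\deg u)^2+\sum\xi_i^2=2(\deg u)^2-4u\cdot u$, which does not depend on the marking. Let
\begin{equation*}
  \Ch:=\{u\in\Pic_\RR\mid u_5\ge0,\ \xi_1\ge\xi_2\ge\xi_3\ge\xi_4\ge|\xi_5|\}.
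\end{equation*}
By \eqref{eq:deg}, we have $\deg u\gg|u|$ on $\Ch$.

\begin{lemma}\label{lem:marking}
  Every nef class lies in the cone $\Ch$ of some marking.
\end{lemma}

\begin{proof}
  The conditions read $u_1\ge\dots\ge u_5\ge0$ and $(l-e_1-e_2)\cdot u\ge u_3$. All negative curves are defined over $K$. Contract a $(-1)$-curve of least $u$-degree, push $u$ forward, and do this three times. A $(-1)$-curve on the new surface pulls back to an effective divisor containing a $(-1)$-curve, so the least degree never decreases. We reach a two-fold blow-up of $\PP^2_K$, on which $e_2$ and $l-e_1-e_2$ are $(-1)$-curves. Their degrees are therefore at least $u_3$. Finally, either $e_1-e_2$ is effective, or the first two blow-ups may be interchanged.
\end{proof}

Fix a marking. No curve on $\tS$ has self-intersection below $-2$. Hence the five centers define a curvilinear subscheme $Z\subset\PP^2_K$ of length $5$ which meets every line in length at most $3$. In general coordinates $(1:x:y)$, the scheme $Z$ lies in the affine plane and is embedded by $x$. So there are $f\in K[\theta]$ of degree at most $4$ and $a_1,\dots,a_5\in K$, not necessarily distinct, such that the $i$-th center is the point $x=a_i$ on the strict transform of $y=f(x)$. Put
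\begin{equation*}
  P_i:=\prod_{j\le i}(\theta-a_j),\qquad Q_i:=\prod_{j>i}(\theta-a_j),\qquad A:=K[\theta]/(Q_0).
\end{equation*}
Above the affine plane, $y-f(x)$ and $P_i(x)$ generate the ideal sheaf of $e_1+\dots+e_i$.

For $r\in A$, let $\res(r)$ be the sum of the finite residues of $r/Q_0$, and put
\begin{equation*}
  \bar r:=(\res(r),\res(\theta r),\res(fr))\in K^3,\qquad W:=\{r\in A\mid\bar r=0\}.
\end{equation*}
The pairing $\res(rr')$ is perfect. The algebra $A$ has at most $32$ ideals, all of them principal. An ideal $J$ is the orthogonal complement of the ideal of a subscheme $Z_J\subset Z$ of length $\dim J$, and $\bar J$ is the cone over the linear span of $Z_J$. It follows that $\dim W=2$ and that:
\begin{enumerate}
\item[(W1)] every nonzero $w\in W$ has $\dim wA\ge3$;
\item[(W2)] $W$ lies in no maximal ideal;
\item[(W3)] if $\dim J\le3$ and the span of $Z_J$ meets $U$, then $\dim J=3$ and $J\cap W=0$.
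\end{enumerate}
Indeed, a subscheme of length $2$ spans a line, whose strict transform is a negative curve, and a subscheme of length $4$ spans the plane.

\subsection{A tower of punctured planes}

Let $M_5:=K[\theta]^2$. For $i=5,\dots,1$, choose a nonzero vector $\vv_i$ in the plane $\VV_i:=M_i/(\theta-a_i)M_i$, and let $M_{i-1}\subset M_i$ be the preimage of $K\vv_i$. Let $\BB_i$ be the variety of all $(\vv_{i+1},\dots,\vv_5)$, and put $\BB:=\BB_0$. Then $\VV_i$ is a vector bundle on $\BB_i$, and $\BB_{i-1}$ is the complement of its zero section.

We have $\det M_i=(Q_i)$, so $\det(\cdot,\cdot)/Q_i$, evaluated at $a_i$, is an area form on $\VV_i$. The product of these forms is a gauge form $\omega$ on $\BB$.

Since $M_i\supset Q_iK[\theta]^2$, all $\VV_i$ are subquotients of $A^2$. Hence $\GL_2(A)$ acts on the tower, and $\SL_2(A)$ preserves the area forms. Let $w\in W$ act through $n(w)$. Let $t=(t_0,\dots,t_5)\in T:=\GG_m^6$ act through $\mathrm{diag}(t_0,1)$, followed by multiplication of each $\vv_i$ by $t_i$. This gives an action of $\Gr:=W\rtimes T$. On the fibers of $\BB_{i-1}\to\BB_i$, the element $t$ acts by linear maps of determinant $t_0t_i^2$.

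The variety $\Fl:=\BB/\GG_m^5$ of chains $(M_i)$ is an iterated $\PP^1$-bundle, and it is closed in a product of Grassmannians of $A^2$.

Let $\eta_i$ be the second coordinate of $\vv_i$, evaluated at $a_i$. By descending induction, the open set $\eta_1\cdots\eta_5\ne0$ is isomorphic to $A\times\GG_m^5$ via
\begin{equation*}
  M_i=\{(m,m')\mid m\equiv rm' \bmod Q_i\},\qquad \vv_i=\eta_i\cdot(r,1).
\end{equation*}
There, $n(w)t$ maps $(r,\eta_i)$ to $(t_0r+w,t_i\eta_i)$. Writing $r=\sum r_iQ_i$, we find
\begin{equation}\label{eq:omega}
  \omega=\pm\eta_1\cdots\eta_5\dd\eta_1\cdots\mathrm{d}\eta_5\dd r.
\end{equation}
Filtering by the $M_j$ shows that $\eta_{i+1}\cdots\eta_5$ is the determinant of the map $K[\theta]/(Q_i)\to K[\theta]^2/M_i$, $m\mapsto(m,0)$. So, for points with values in a ring $R$,
\begin{equation}\label{eq:fitting}
  \eta_{i+1}\cdots\eta_5\text{ generates the Fitting ideal of }R[\theta]/\pr_2(M_i).
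\end{equation}

\begin{lemma}\label{lem:torsor}
  There is a $\Gr$-invariant open subset $\YY\subset\BB$, with complement of codimension at least $2$, on which $(r,\eta_i)\mapsto[\bar r]$ extends to a $\Gr$-torsor $\pi:\YY\to\tS$. We have $\Div\eta_i=\pi^*e_i$ on $\YY$. The quotient $\YY/W$ is a universal torsor, and the character $t_i$ corresponds to $e_i$ for $0\le i\le5$.
\end{lemma}

\begin{proof}
  The $r\in A$ with $[\bar r]\in\PP^2\smallsetminus Z$ form a torsor over $\PP^2\smallsetminus Z$ under $W\rtimes\GG_m$. We extend it over the exceptional curves. Let $O\subset\tS$ be a small open set above the affine plane, and let $\gamma_i$ generate $(y-f(x),P_i(x))$ on $O$. Choose $r_*\in A$ with $\bar r_*=(0,0,1)$, and put
  \begin{equation*}
    h_i:=\frac{Q_i(\theta)-Q_i(x)}{\theta-x},\qquad r_O:=\frac{h_0+(y-f(x))r_*}{\gamma_5}.
  \end{equation*}
  We have $\res(h_0p)=p(x)$ for $\deg p\le4$, so $\bar r_O=\gamma_5^{-1}(1,x,y)$. The rational sections $r_O$ differ by units. Declaring them to be trivializations gives a $W\rtimes\GG_m$-torsor $\YY_0\to\tS$ with an equivariant birational map to $\Fl$.

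  We claim that this map is a morphism. Since $(y-f(x))r_*/\gamma_5$ is regular, it is enough to extend the lattices $M_i$ attached to $r=h_0/\gamma_5$ over $O$. The regular functions $\alpha_i:=P_i(x)/\gamma_i$ and $\beta_i:=\gamma_5/\gamma_i$ have no common zero, because $\beta_i$ divides $(y-f(x))/\gamma_i$. Also $\beta_i\mid\alpha_iQ_i(x)$. From $h_0\equiv P_i(x)h_i\bmod Q_i$ we get $r\equiv\alpha_ih_i/\beta_i\bmod Q_i$. So nothing is to prove where $\beta_i$ is a unit. Where $\alpha_i$ is a unit, $M_i$ contains the regular vectors
  \begin{equation*}
    (\alpha_ih_i,\ \beta_i),\qquad(-\alpha_iQ_i(x)/\beta_i,\ \theta-x).
  \end{equation*}
  Their determinant is $\alpha_iQ_i(\theta)$, so they span an extension of $M_i$ with locally free quotient. This proves the claim. By \eqref{eq:fitting}, it also shows that $\eta_{i+1}\cdots\eta_5$ pulls back to a unit times $\beta_i$. Hence $\Div\eta_i$ pulls back to $e_i$.

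  By \eqref{eq:omega}, the form $\mathrm{d}r$ has divisor $-2\sum\Div\eta_i$ on $\Fl$. On $\YY_0$ we have $r=t_0r_O+w$, so $\mathrm{d}r$ is a constant times $t_0^2\gamma_5^{-3}\dd t_0\dd x\dd y\dd w$. Its divisor is $-3\sum e_i+\sum e_i$. Therefore $\YY_0\to\Fl$ is \'etale and birational, hence an open immersion. Let $\YY$ be the preimage of $\YY_0$.

  The function $\eta_i$ has weight $t_i$. The function $\eta_1\cdots\eta_5\res(r)$ has weight $t_0\cdots t_5$ and cuts out a line. This identifies the characters. Finally, over a finite field $\FF_q$ of good reduction, $\Fl\smallsetminus\YY_0$ has $(q+1)^5-q^2(q-1)(q^2+6q+1)=O(q^3)$ points, so its dimension is at most $3$.
\end{proof}

By (W2), $W$ contains a unit $w_1$ of $A$. The automorphism $\mathrm{diag}(w_1^{-1},1)$ of the tower commutes with $T$, fixes the $\eta_i$, and multiplies $\omega$ by a constant. Transporting $\YY$, $\pi$ and $r\mapsto\bar r$ by it, we may assume from now on that
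\begin{equation*}
  W=K+K\lambda
\end{equation*}
for some $\lambda\in A$ that is integral over $\OO_K$. Properties (W1)--(W3) are unaffected.

\subsection{Heights}

Extend $-K_\tS$ to a basis of $\Pic(\tS)$, and choose smooth adelic metrics for the other members. For $\xx\in\tS(K)$, define $h(\xx)\in\Pic_\RR$ by requiring that $\chi\cdot h(\xx)$ be the logarithmic height of $\xx$ with respect to each $\chi\in\Pic(\tS)$. Thus $\deg h(\xx)=\log H(\xx)$. For a smooth function $\varphi$ supported in the unit ball of $\Pic_\RR$, let
\begin{equation*}
  c_\varphi(u):=\sum_{\xx\in U(K)}\frac{\varphi(h(\xx)-u)}{H(\xx)}.
\end{equation*}
This function does not depend on a marking. Until Section~\ref{sec:proof}, we assume that $\|\varphi\|_{C^2}\le1$.

The negative curves generate the effective cone \cite{DJT08}, and their heights are bounded below on $U(K)$. Hence
\begin{equation}\label{eq:support}
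  c_\varphi(u)=0\text{ unless $u$ is within distance $O(1)$ of }\Nef(\tS).
\end{equation}

Fix a finite set $\Sigma$ of places, containing the infinite ones, with the following properties. The ring $\OO_\Sigma$ is principal. For every marking, the nonzero differences $a_i-a_j$ are units of $\OO_\Sigma$, and the preceding constructions and statements hold over $\OO_\Sigma$ and its residue fields. Outside $\Sigma$, the metrics come from the resulting models. Let $K_\Sigma:=\prod_{v\in\Sigma}K_v$ and $\hO:=\prod_{\p\notin\Sigma}\OO_\p$, and let $\Ad^\Sigma$ be the ring of adeles outside $\Sigma$.

The metrics correspond to $W$-invariant functions $\nu_v:\YY(K_v)\to\Pic_\RR$ with
\begin{equation*}
  \chi\cdot\nu_v(tb)=\log|\chi(t)|_v+\chi\cdot\nu_v(b).
\end{equation*}
They vanish on $\YY(\OO_\p)$ for $\p\notin\Sigma$, and $\sum_v\nu_v(b)=h(\pi(b))$ for $b\in\YY(K)$. Put $\nu:=\sum_{v\in\Sigma}\nu_v$.

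By the unit theorem, $W(K_\Sigma)\rtimes T(\OO_\Sigma)$ acts properly and cocompactly on $\{|\nu|\le2\}\subset\YY(K_\Sigma)$. Dividing a bump function by its average over this group, we obtain a compactly supported $\psi\ge0$ on $\YY(K_\Sigma)$, Lipschitz at the infinite places and locally constant at the finite ones, with
\begin{equation}\label{eq:cutoff}
  \sum_{t\in T(\OO_\Sigma)}\int_{W(K_\Sigma)}\psi(n(w)tb)\dd w=1\qquad\text{if }|\nu(b)|\le1.
\end{equation}
Here $\mathrm{d}w$ includes the factor $|\Delta_K|^{-1}$. Let $\Phi_\Sigma:=\psi\,\varphi(\nu)\,e^{-\deg\nu}$, extended by zero to $\BB(K_\Sigma)$.

Let $t_u\in T(\Ad)$ have components $(e^{u_i/d})_i$ at the infinite places and $1$ elsewhere. For $0\le i\le4$ and a function $\Phi$ on $\BB_i(\Ad)$, put
\begin{equation*}
  N_i(\Phi;u):=e^{-\xi_{i+1}-\dots-\xi_5}\int_{[W]}\sum_{\substack{b\in\BB_i(K)\\\eta_5(b)\ne0}}\Phi(t_u^{-1}n(w)b)\dd w.
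\end{equation*}
Since $\OO_\Sigma$ is principal, each $\xx\in U(K)$ has a lift $b_\xx\in\YY(\OO_\Sigma)$.

\begin{lemma}\label{lem:unfold}
  \textup{(1)} Let $\Psi$ be a $\Gr(\hO)$-invariant function on $\BB(\Ad^\Sigma)$, bounded and supported in $\BB(\hO)$. The points $b$ above $\xx\in U(K)$ contribute
  \begin{equation*}
    \sum_{\gamma\in\Gr(\hO)\backslash\Gr(\Ad^\Sigma)}\Psi(\gamma b_\xx)\frac{\varphi(h(\xx)+h_\gamma-u)}{H(\xx)e^{\deg h_\gamma}},\qquad h_\gamma:=-\sum_{\p\notin\Sigma}\nu_\p(\gamma b_\xx),
  \end{equation*}
  to $N_0(\Phi_\Sigma\otimes\Psi;u)$. For $\Psi=1_{\YY(\hO)}$, this is $\varphi(h(\xx)-u)/H(\xx)$.

  \textup{(2)} We have $\int_{\BB(\Ad)}\Phi_\Sigma\otimes1_{\YY(\hO)}=\tau_H\int\varphi$.
\end{lemma}

\begin{proof}
  (1) We unfold, and use $t^{-1}n(w)=n(w/t_0)t^{-1}$ and \eqref{eq:deg}. The contribution becomes
  \begin{equation*}
    e^{-\deg u}\sum_{t\in T(K)}\int_{W(\Ad)}(\Phi_\Sigma\otimes\Psi)(n(w)t_u^{-1}tb_\xx)\dd w.
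  \end{equation*}
  The class of $t$ modulo $T(\OO_\Sigma)$ and that of $w$ in $W(\Ad^\Sigma)/W(\hO)$ parameterize the cosets $\gamma$. The value of $\nu$ in the integrand is $h(\xx)+h_\gamma-u$. Now apply \eqref{eq:cutoff}.

  (2) This is the usual computation on a universal torsor \cite{Sal98}. The form $\omega/\mathrm{d}w$ is a gauge form of weight $-K_\tS$ on $\YY/W$. So $e^{-\deg\nu_v}|\omega/\mathrm{d}w|_v$ is the product of Peyre's local measure with the measure $\prod_i\mathrm{d}t_i/|t_i|_v$ on the fibers, up to constants whose product over $v$ is $1$. In particular, $\YY(\OO_\p)$ has volume $(1-\N\p^{-1})^6\omega_{H,\p}$ for $\p\notin\Sigma$. By the class number formula, the measure $|\Delta_K|^{-1/2}\prod_{v\in\Sigma}\mathrm{d}t_v/|t_v|_v$ on $K_\Sigma^\times/\OO_\Sigma^\times$ is pushed forward by $\log|\cdot|$ to $\rho_K\prod_{\p\in\Sigma}(1-\N\p^{-1})$ times Lebesgue measure. Of the factor $|\Delta_K|^{-5}$ in the measure on $\BB(\Ad)$, the groups $W$ and $T$ use $|\Delta_K|^{-1}$ and $|\Delta_K|^{-3}$. The claim follows from \eqref{eq:cutoff}.
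\end{proof}

\section{Primitive vectors and coprimality conditions}\label{sec:sieve}

\subsection{Primitive vectors in a plane}

Fix projective embeddings of the $\BB_i$ over $\OO_\Sigma$. They define distances on $\BB_i(K_v)$. Let $\Omega_0:=\operatorname{supp}\psi\times\BB(\hO)$, and let $\Omega_i$ be its image in $\BB_i(\Ad)$. A function on $\BB_i(\Ad)$ has \emph{complexity} $L\ge1$ if:
\begin{itemize}
\item it is supported in $\Omega_i$, bounded by $L$, and $L$-Lipschitz at the infinite places;
\item for some ideal $\n\subset\OO_K$ with $\N\n\le L$, its restriction to $\BB_i(K_\Sigma)\times\BB_i(\hO)$ is unchanged when each finite component moves by at most $|\n|_\p$.
\end{itemize}

In the next lemma we consider such functions on the punctured plane $\BB_4$. There we allow any fixed compact subset of $\BB_4(K_\Sigma)$ as the first factor of $\Omega_4$.

For $g\in\GL_2(\Ad)$ and a nonzero linear form $\ell$ on $K^2$, let $\|\ell g\|$ be the product of the standard local norms of $\ell\circ g$. The \emph{width} of $g$ is $\wid(g):=\min_\ell\|\ell g\|$. By Minkowski's theorem and Hadamard's inequality,
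\begin{equation}\label{eq:width}
  \wid(g)\ll|\det g|^{1/2},\qquad\|\ell g\|\,\|\ell'g\|\ge|\det g|\quad\text{if }\ell'\notin K\ell.
\end{equation}

\begin{lemma}\label{lem:plane}
  Let $\phi$ have complexity $L$, let $D:=|\det g|$, and put
  \begin{equation*}
    \Theta:=\sum_{\vv\in K^2\smallsetminus0}\phi(g^{-1}\vv),\qquad
    \Theta_\ell:=\sum_{\alpha\in K^\times}\int_{\{\vv\in\Ad^2\mid\ell(\vv)=\alpha\}}\phi(g^{-1}\vv)\dd\vv.
  \end{equation*}
  \begin{enumerate}
  \item We have $\Theta\ll(1+D)\|\phi\|_\infty$ and $\Theta_\ell\ll D\|\phi\|_\infty$. Here only the support condition on $\phi$ is needed.
  \item If $D\ge1$ and $\|\ell g\|\ll D^{1/2}$, then $\Theta=\Theta_\ell+O(L^CD^{1-\delta})$.
  \item We have $\Theta_\ell=D\int\phi+O(L^CD\|\ell g\|^{-\delta})$. If $D\ge1$, then also $\Theta=D\int\phi+O(L^CD\wid(g)^{-\delta})$.
  \item Let $n_\ell(s)$ be a nontrivial one-parameter group of transvections over $K$ that preserves $\ell$. The $s\in\Ad/K$ with $\|\ell'n_\ell(s)g\|\le Y$ for some $\ell'\notin K\ell$ have measure $\ll Y^2/D$.
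  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $F$ be a function on $\Ad$ with support in a fixed compact set, bounded by $L$, $L$-Lipschitz on $K_\infty$, and periodic modulo $\n$, where $\N\n\le L$. For $s\in\Ad$ and $t\in\Ad^\times$,
  \begin{equation}\label{eq:line}
    \sum_{\beta\in K}F((\beta+s)/t)=|t|\int F+O\bigl(L^C(1+|t|^{1-1/d})\bigr).
  \end{equation}
  Indeed, the idele classes of norm $1$ form a compact group. So $t^{-1}K$ has a fundamental domain that lies in $\prod\n\OO_\p$ at the finite places and has archimedean diameter $\ll(L/|t|)^{1/d}$. Likewise, a fixed compact set contains $O(1+|t|)$ points of any translate of $t^{-1}K$. By the product formula, it contains $O(|t|)$ nonzero points of $t^{-1}K$.

  Choose $K$-coordinates $(\beta,\alpha)$ with $\alpha=\ell(\vv)$. Apply the Iwasawa decomposition and absorb the compact factor into $\phi$. Then
  \begin{equation*}
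    g^{-1}\vv=((\beta+s_0\alpha)/t,\ \alpha/t'),\qquad|t'|=\|\ell g\|,\quad|tt'|=D.
  \end{equation*}

  (1) There are $O(|t'|)$ relevant $\alpha\ne0$. Each gives $O(1+|t|)$ points and a set of measure $O(|t|)$. For $\alpha=0$, the idele $\beta/t$ lies in a fixed compact subset of $\Ad^\times$, which leaves $O(1)$ points. To bound $\Theta$, take $\ell$ with $\|\ell g\|=\wid(g)$.

  (2) Write $\phi(y,z)$ as a function $F(y,z)$ that is periodic modulo an ideal of norm $O(L)$, times the condition that $(y,z)$ be primitive at all $\p\nmid\n$ outside $\Sigma$. For fixed $\alpha\ne0$, detect this condition by M\"obius inversion over the divisors $\dfr$ of $\alpha/t'$ composed of such primes. There are $O(|t'|^\epsilon)$ of them. The condition $\dfr\mid y$ amounts to multiplying $t$ by an idele of norm $\N\dfr^{-1}$. By \eqref{eq:line}, the total error is $\ll L^C(1+|t'|^{1+\epsilon}|t|^{1-1/d})$. This suffices, as $|t|\gg D^{1/2}$.

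  (3) With $F_1(z):=\int F(y,z)\dd y$, we have
  \begin{equation*}
    \Theta_\ell=|t|\sum_\dfr\frac{\mu_K(\dfr)}{\N\dfr}\sum_{\substack{\alpha\in K^\times\\\dfr\mid\alpha/t'}}F_1(\alpha/t').
  \end{equation*}
  Put $X:=|t'|/\N\dfr$. The inner sum is $X\int F_1+O(L^CX^{1-1/(2d)})$, by \eqref{eq:line} if $X\ge1$ and trivially otherwise. Summing over $\dfr$ gives the first claim. The second follows from (1) if $\wid(g)<1$. Otherwise, use (2) with $\|\ell g\|=\wid(g)$.

  (4) Up to scalars, the forms $\ell'$ are $\beta+c\alpha$ with $c\in K$. After unfolding the sum over $c$, the measure is at most $|t/t'|$ times the volume of $\{s\in\Ad\mid\prod_v\max\{1,|s|_v\}\le X\}$, where $X:=Y/|t|$. Sorting by the denominator ideal $\dfr$ of $s$, this volume is $\ll\sum_{\N\dfr\le X}\N\dfr\,(X/\N\dfr)^{3/2}\ll X^2$.
\end{proof}

We apply the lemma to the tower as follows. Let $g=g_0t_u$ with $g_0\in\SL_2(A\otimes\Ad)$, and let $b\in\BB_i(K)$ with $g^{-1}b\in\Omega_i$. Choose a $K$-frame of $\VV_i$ at $b$. Choose an adelic frame at $g^{-1}b$ that is integral outside $\Sigma$ and lies in a fixed compact set at $\Sigma$. Let both have area $1$. If $\Phi$ has complexity $L$ on $\BB_{i-1}(\Ad)$, then
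\begin{equation}\label{eq:fiber}
  \sum_{\vv_i}\Phi(g^{-1}(\vv_i,b))=\sum_{\vv\in K^2\smallsetminus0}\phi(g_i^{-1}\vv),\qquad|\det g_i|=e^{\xi_i},
\end{equation}
where $\phi$ has complexity $O(L)$.

\begin{lemma}\label{lem:upper}
  We have $N_i(1_{\Omega_i};u)\ll\prod_{j=i+1}^4(1+e^{-\xi_j})$. Moreover, $c_\varphi(u)\ll\|\varphi\|_\infty$ for all $u$, and $\Zt(s)$ converges for $\Re s>1$.
\end{lemma}

\begin{proof}
  Apply the first bound of Lemma~\ref{lem:plane}(1) to $\vv_{i+1},\dots,\vv_4$. The sum over $\vv_5$ and the integral over $[W]$ combine to $\Theta_{\eta_5}$, to which the second bound applies.

  By \eqref{eq:support} and Lemma~\ref{lem:marking}, we may bound $c_\varphi(u)$ using a marking with $\xi_1,\dots,\xi_4\ge-O(1)$. So the second claim follows from Lemma~\ref{lem:unfold}(1). It implies the third, since $\deg u\gg|u|$ on the nef cone.
\end{proof}

\subsection{The coprimality conditions}

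We have to replace $\YY(\hO)$ by conditions of small modulus. The main point is a local estimate.

\begin{lemma}\label{lem:tree}
  Let $\epsilon>0$, and let $\p\notin\Sigma$ have norm $q\ge q_0(\epsilon)$. Let $b\in\YY(\OO_\p)$ with $\pi(b)\in U(K_\p)$. For $\gamma=n(w)t\in\Gr(K_\p)$ put $F(\gamma):=v_\p(t_0^3t_1^2\cdots t_5^2)$. Let
  \begin{equation*}
    \sigma_\p(b):=\sum_\gamma q^{-(1+\epsilon)F(\gamma)},
  \end{equation*}
  where $\gamma$ runs over the nontrivial classes in $\Gr(\OO_\p)\backslash\Gr(K_\p)$ with $\gamma b\in\BB(\OO_\p)$. Then $\sigma_\p(b)\ll q^{-1}$. If $\pi(b)$ lies in $U$ modulo $\p$, then $\sigma_\p(b)\ll q^{-3}$.
\end{lemma}

\begin{proof}
  Let $\varpi$ be a uniformizer, $A_\p:=\OO_\p[\theta]/(Q_0)$, and $r\in A\otimes K_\p$ the coordinate of $b$. Since $\Fl$ is proper, the classes $\gamma$ with $\gamma b\in\BB(\OO_\p)$ correspond bijectively to their images for the group $W\rtimes\GG_m$. We identify the class of $r\mapsto r':=\varpi^{-j}(r-w)$ with the ball $w+\varpi^jW(\OO_\p)$. These balls form a tree. Each has one parent and $q^2$ children, indexed by $W(\FF_q)$. We call the trivial class the \emph{origin}.

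  \emph{Increments of $F$.} The lattice $M_0$ of $\gamma b$ defines the submodule $M:=\{(r'm,m)\}\cap A_\p^2$. Let $\varpi^{s_1},\dots,\varpi^{s_5}$, with $s_i\in\ZZ\cup\{\infty\}$, be the elementary divisors of multiplication by $r'$ relative to $A_\p$. By \eqref{eq:fitting},
  \begin{equation*}
    F=-3j+2\sum_i\max\{0,-s_i\}+\text{constant}.
  \end{equation*}
  Let $\overline M\subset\overline A{}^2$ be the reduction of $M$; it has dimension $5$. For $w\in W(\FF_q)$, consider the $\overline A$-linear maps $\overline M\to\overline A$ given by
  \begin{equation*}
    p_w(m,m'):=m-wm',\qquad p_\infty(m,m'):=m'.
  \end{equation*}
  Let $k(w)$ and $k(\infty)$ be the dimensions of their kernels. Then $k(\infty)$ is the number of $s_i<0$, and $k(0)$ is the number of $s_i>0$. Hence $F$ increases
  \begin{equation*}
    \text{by }3-2k(\infty)\text{ towards the parent},\qquad\text{by }7-2k(w)\text{ towards the child }w.
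  \end{equation*}
  We have $k(\infty)+k(w)\le5$. By (W1), $k(w)+k(w')\le7$ for $w\ne w'$. So any two increments at one vertex have nonnegative sum. Thus the increments never decrease along a path without backtracking.

  Anticanonical sections are $W$-invariant functions on $\YY$ without a common zero, and they extend to $\BB$ by Lemma~\ref{lem:torsor}. Their least valuation at $\gamma b$ is $F(\gamma)$, so $F\ge0$. As $F$ vanishes at the origin and increments are odd, all increments on paths leaving the origin are at least $1$.

  \emph{Reduction to the first edge.} If $k(w)=k(w')=3$, then the two kernels meet, so $w-w'$ is not a unit. By (W2), at most $5q+1$ edges at any vertex have increment $1$. The edges at a vertex that lead away from the origin therefore have total weight at most
  \begin{equation*}
    (5q+1)q^{-1-\epsilon}+(q^2+1)q^{-3}\le\tfrac12.
  \end{equation*}
  So $\sigma_\p(b)$ is at most twice the sum of $q^{-F}$ over the neighbors of the origin. At the origin, we know that $k(\infty)\le1$ and $k(w)\le3$.

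  \emph{The first edge.} If $k(w)=3$, then the image of $p_w$ is an ideal $J$ of dimension $2$. We claim that $J$ determines $w$; this gives the first bound. Suppose that $w'\ne w$ gives the same ideal. The map $p:=p_w-p_{w'}=(w'-w)p_\infty$ takes values in $J$, and by (W1) its rank is at least $3-k(\infty)$. Hence $k(\infty)=1$, and $p$ maps onto $J$. The ideal $J':=p_w(\ker p_\infty)$ has dimension $1$. Both $p_w$ and $p$ induce nonzero $\overline A$-linear maps from $\overline M/\ker p_\infty$ to $J/J'$. The source is isomorphic to an ideal, hence cyclic, so the two maps are proportional. Thus some $p_w-cp=p_{w+c(w'-w)}$ takes values in $J'$. Its kernel has dimension at least $4$, a contradiction.

  Finally, let $\pi(b)$ lie in $U$ modulo $\p$. Then $r\in A_\p$, so $k(\infty)=0$ and $k(w)=5-\dim(r-w)\overline A$. By (W3), we have $k(w)\le2$, with equality for only $O(1)$ values of $w$. Hence $\sigma_\p(b)\ll q^{-3}+q^2q^{-5}$.
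\end{proof}

\begin{lemma}\label{lem:sieve}
  Let $\epsilon>0$ and $L\ge L_0(\epsilon)$. There is a sum $\Phi_L$ of $O(L^2)$ functions of complexity $O_\epsilon(L^2)$ such that, for all $u$,
  \begin{equation*}
    c_\varphi(u)=N_0(\Phi_L;u)+O_\epsilon(L^{-1/4}e^{\epsilon|u|}).
  \end{equation*}
  Moreover, $\int\Phi_L\to\tau_H\int\varphi$ as $L\to\infty$.
\end{lemma}

\begin{proof}
  Call $b\in\BB(\hO)$ \emph{bad at $\p$} if $b_\p\notin\YY(\OO_\p)$. Let $\Psi_{\dfr,\q}$ be the characteristic function of those $b\in\BB(\hO)$ that are bad at all $\p\mid\dfr$, are bad at no prime of norm below $q_0(\epsilon)$, and lie in $\pi^{-1}(U)$ modulo $\q$. Let $\mathcal Q$ be the set of primes with $L<\N\q\le2L$. With $\dfr$ coprime to $\Sigma$, put
  \begin{equation*}
    \Phi_L:=\frac1{|\mathcal Q|}\sum_{\q\in\mathcal Q}\sum_{\N\dfr\le L}\mu_K(\dfr)\,\Phi_\Sigma\otimes\Psi_{\dfr,\q}.
  \end{equation*}
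  The points that are bad at $\p$ have density $O(\N\p^{-2})$, and the condition at $\q$ has density $1+O(1/L)$. So the last claim follows from Lemma~\ref{lem:unfold}(2).

  Because of the condition at $\q$, only points above $U(K)$ contribute to $N_0(\Phi_L;u)$. We use Lemma~\ref{lem:unfold}(1). For $\xx\in U(K)$, let $\mathfrak b(\xx)$ be the product of the primes outside $\Sigma$ modulo which $\xx$ is not in $U$. Then $\N\mathfrak b(\xx)\ll H(\xx)^{O(1)}$. For the relevant $\xx$, only $O(1+|u|)$ primes $\q$ divide $\mathfrak b(\xx)$. By Lemma~\ref{lem:upper}, the trivial cosets contribute
  \begin{equation*}
    c_\varphi(u)+O((1+|u|)L^{-1}\log L).
  \end{equation*}

  For a nontrivial coset $\gamma$, let $\mathfrak k$ be the product of the primes at which it is nontrivial. These are the primes at which $\gamma b_\xx$ is bad. The sum of $\mu_K(\dfr)$ over $\dfr\mid\mathfrak k$ with $\N\dfr\le L$ vanishes if $\N\mathfrak k\le L$, so it is always $\ll L^{-1/4}\N\mathfrak k^{1/2}$. The coset contributes only if $H(\xx)e^{\deg h_\gamma}\ll e^{|u|}$, and $e^{\deg h_\gamma}=\prod_\p\N\p^{F(\gamma_\p)}$. So the nontrivial cosets contribute
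  \begin{equation*}
    \ll L^{-1/4}e^{\epsilon|u|}\sum_{\xx\in U(K)}H(\xx)^{-1-\epsilon}\prod_{\substack{\p\notin\Sigma\\\N\p\ge q_0(\epsilon)}}\bigl(1+\N\p^{1/2}\sigma_\p(b_\xx)\bigr).
  \end{equation*}
  By Lemma~\ref{lem:tree}, the product is $\ll\prod_{\p\mid\mathfrak b(\xx)}(1+O(\N\p^{-1/2}))\ll_\epsilon H(\xx)^{\epsilon/2}$. The sum then converges by Lemma~\ref{lem:upper}.
\end{proof}

\section{Summations away from the anticanonical ray}\label{sec:away}

Let $u^*\in\Ch$ with $|u^*|=1$, and denote its coordinates by $u_i^*$ and $\xi_i^*$. We say that $u$ is \emph{close to} $u^*$ if $\bigl|u/|u|-u^*\bigr|<\kappa$, for a sufficiently small $\kappa>0$. In this section, $\kappa$ and $\delta$ may depend on $d$ and on the coordinates of $u^*$.

\begin{lemma}\label{lem:away}
  Suppose that $\xi_1^*>0$. There is $\zeta\in\Pic_\RR$ with $\deg\zeta>0$ such that
  \begin{equation}\label{eq:stable}
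    N_0(\Phi;u+s\zeta)=N_0(\Phi;u)+O(L^Ce^{-\delta|u|})
  \end{equation}
  whenever $u$ is close to $u^*$, $|s|\le1$, and $\Phi$ has complexity $L$. If $u^*$ lies in the interior of $\Ch$, then moreover $N_0(\Phi;u)=\int\Phi+O(L^Ce^{-\delta|u|})$.
\end{lemma}

The proof occupies the rest of this section. We may assume that $|u|$ is large. A linear form in $u$ that vanishes at $u^*$ is $O(\kappa|u|)$, and one that is positive at $u^*$ is $\gg|u|$. In particular, Lemma~\ref{lem:upper} gives
\begin{equation}\label{eq:crude}
  N_i(1_{\Omega_i};u)\ll e^{O(\kappa|u|)}.
\end{equation}
We choose $\kappa$ last, so that such factors are absorbed by the savings below. Let $k\ge1$ be the number of $i\le4$ with $\xi_i^*>0$.

\subsection{Linear forms on the fibers}

For each $i\le k$ we need a nowhere vanishing linear form $\ell_i$ on $\VV_i$, defined over $\OO_\Sigma$. As a function on $\BB_{i-1}$, it should be $W$-invariant and have some $T$-weight $\chi_i$. There are three constructions.
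\begin{enumerate}
\item[(a)] If $a_i\notin\{a_{i+1},\dots,a_5\}$, then evaluation at $a_i$ identifies $\VV_i$ with $K^2$. Take $\ell_i:=\eta_i$ and $\chi_i=e_i$.
\item[(b)] If $j>i$ is least with $a_j=a_i$, then the natural map $\VV_i\to\VV_j$ has image $K\vv_j$. Define $\ell_i$ by $\vv_i\mapsto\ell_i(\vv_i)\vv_j$. Here $\chi_i=e_i-e_j$, so $\chi_i\cdot u=(\xi_i-\xi_j)/2$.
\item[(c)] Suppose that $a_i\notin\{a_{i+1},\dots,a_4\}$ and that $\lambda$ is constant modulo $(\theta-a_i)(\theta-a_5)$. For $m\in M_i\subset M_4$, the polynomial $\det(m,\vv_5)$ is divisible by $\theta-a_5$, where $\vv_5\in K^2$ is regarded as a constant vector. Let $\ell_i(m)$ be the value of the quotient at $a_i$. This form is nonzero on $Q_iK^2\subset M_i$. It is $W$-invariant, since $n(w)$ is a constant matrix modulo $(\theta-a_i)(\theta-a_5)$. Here $\chi_i=e_0+e_i+e_5$, so $\chi_i\cdot u=(\xi_i+\xi_5)/2$.
\end{enumerate}
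We use (c) if it is available and $\xi_5^*<0$. Otherwise we use (a) or (b). In all cases $\chi_i\cdot u^*\ge0$. In the notation of \eqref{eq:fiber}, with $g^{-1}=t_u^{-1}n(w)$, the compactness of $\Omega_i$ gives
\begin{equation}\label{eq:form}
  \|\ell_ig_i\|\asymp e^{\chi_i\cdot u}.
\end{equation}

\subsection{The summations over $\vv_1,\dots,\vv_k$}

\begin{lemma}\label{lem:step}
  Let $i\le k$, and let $\Phi$ have complexity $L$ on $\BB_{i-1}(\Ad)$. For $b\in\BB_i(\Ad)$ put
  \begin{equation*}
    \Phi'(b):=
    \begin{cases}
      \displaystyle\int\Phi(\vv,b)\dd\vv&\text{if }\chi_i\cdot u^*>0,\\[2ex]
      \displaystyle e^{-\chi_i\cdot u}\sum_{\alpha\in K^\times}\int_{\ell_i(\vv)=\alpha/\chi_i(t_u)}\Phi(\vv,b)\dd\vv&\text{if }\chi_i\cdot u^*=0,
    \end{cases}
  \end{equation*}
  where $\vv$ runs over the adelic fiber of $\VV_i$ at $b$. Then $\Phi'$ has complexity $O(L)$, and for $u$ close to $u^*$,
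  \begin{equation*}
    N_{i-1}(\Phi;u)=N_i(\Phi';u)+O(L^Ce^{-\delta|u|}).
  \end{equation*}
\end{lemma}

\begin{proof}
  At the places in $\Sigma$, use finitely many local trivializations of $\VV_i$ in which $\ell_i$ is a coordinate. At the other primes not dividing $\n$, the local integrals do not depend on $b\in\BB_i(\OO_\p)$. So each of the integrals has complexity $O(L)$, with one ideal for all $\alpha$. Only $O(e^{\chi_i\cdot u})$ values of $\alpha$ occur. This proves the first claim.

  If $\chi_i\cdot u^*=0$, then $\|\ell_ig_i\|\ll e^{\xi_i/2}$ by \eqref{eq:form}. By Lemma~\ref{lem:plane}(2), the sum \eqref{eq:fiber} is
  \begin{equation}\label{eq:replace}
    e^{\xi_i}\bigl(\Phi'(g^{-1}b)+O(L^Ce^{-\delta|u|})\bigr).
  \end{equation}
  We sum the error term using \eqref{eq:crude}.

  Now let $\chi_i\cdot u^*>0$, and put $Y:=\exp(\frac14\min\{\chi_i\cdot u^*,\xi_i^*\}|u|)$. By Lemma~\ref{lem:plane}(3), formula \eqref{eq:replace} holds whenever $\wid(g_i)\ge Y$. Call $(w,b)$ \emph{exceptional} if $\wid(g_i)<Y$. Both \eqref{eq:fiber} and $e^{\xi_i}\Phi'$ are always $O(Le^{\xi_i})$. So it suffices to show that the exceptional pairs contribute $O(e^{-\delta|u|})$ to $N_i(1_{\Omega_i};u)$. By \eqref{eq:form}, an exceptional pair has $\|\ell'g_i\|<Y$ for some $\ell'\notin K\ell_i$. We distinguish three cases.

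  Suppose that we use (c), or (b) with $\xi_j^*\ge0$. Then $\chi_i\cdot u^*\le\xi_i^*/2$. By \eqref{eq:width} and \eqref{eq:form}, there are no exceptional pairs.

  Suppose that we use (a) and $\xi_5^*\ge0$. Then $g_i$ depends only on $w(a_i)$. By Lemma~\ref{lem:plane}(4), the exceptional $w$ have measure $\ll Y^2e^{-\xi_i}\ll Y^{-1}$. For each $w$, the normalized sum over $\vv_{i+1},\dots,\vv_5$ is $\ll e^{O(\kappa|u|)}$ by Lemma~\ref{lem:plane}(1).

  In the remaining case, $\xi_5^*<0$, $a_i\notin\{a_{i+1},\dots,a_4\}$, and $\lambda$ is not constant modulo $(\theta-a_i)(\theta-a_5)$. Then $\VV_i=M_4/(\theta-a_i)M_4$, so we can choose the frames such that $g_i$ depends only on $(w,\vv_5)$. We bound the sums over $\vv_{i+1},\dots,\vv_4$ by Lemma~\ref{lem:plane}(1). The line $W':=\{w\in W\mid w(a_5)=0\}$ fixes $\vv_5$, and it acts on $\VV_i$ by transvections preserving $\ell_i$. These are nontrivial when $\eta_5\ne0$. Indeed, let $0\ne w\in W'$. If $a_i\ne a_5$, then $w(a_i)\ne0$. If $a_i=a_5$, then $w$ has a simple zero at $a_5$, and $n(w)$ moves the class of $\vv_5$ by the nonzero class of $(\eta_5w,0)$. We average over $[W']$ using Lemma~\ref{lem:plane}(4). The contribution is then $\ll e^{O(\kappa|u|)}Y^{-1}N_4(1_{\Omega_4};u)$, which is acceptable.
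\end{proof}

\subsection{The remaining summations}

\begin{proof}[Proof of Lemma~\ref{lem:away}]
  Applying Lemma~\ref{lem:step} $k$ times, we obtain
  \begin{equation*}
    N_0(\Phi;u)=N_k(\Psi;u)+O(L^Ce^{-\delta|u|}).
  \end{equation*}
  The function $\Psi$ depends on $u$ only through the numbers $\chi_i\cdot u$ with $i\le k$ and $\chi_i\cdot u^*=0$. After halving $\kappa$, the same holds at $u+s\zeta$. So we need a class $\zeta$ of positive degree that is orthogonal to these $\chi_i$ and leaves $N_k(\Psi;u)$ unchanged for fixed $\Psi$.

  If $k\le3$, then $N_k(\Psi;u)$ does not involve $u_1,\dots,u_k$. Define $\zeta$ by $e_i\cdot\zeta=1$ for $1\le i\le k$ and $e_i\cdot\zeta=0$ otherwise. Then $\deg\zeta=2k$. We have $\xi_5^*=0$, and $u_i^*>u_j^*\ge0$ for $1\le i\le k<j$. Hence the $\chi_i$ in question have the form $e_i-e_j$ with $j\le k$, and they are orthogonal to $\zeta$.

  If $k=4$, write $t_u=(t_0,\dots,t_5)$. Unfolding gives
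  \begin{equation}\label{eq:last}
    N_4(\Psi;u)=e^{-u_5}\sum_{\alpha\in K^\times}\int_\Ad\Psi(y,\alpha/t_5)\dd y,
  \end{equation}
  which involves only $u_5$. Take $\zeta:=u^*+u_5^*K_\tS$, so that $e_5\cdot\zeta=0$. By \eqref{eq:deg}, $\deg\zeta=\xi_1^*+\dots+\xi_4^*-\xi_5^*>0$. The weights in (b) and (c) are orthogonal to $K_\tS$. If a weight from (a) vanishes at $u^*$, then $u_5^*=0$. So $\zeta$ has the required properties.

  If $u^*$ is an interior point, then $k=4$, $u_5^*>0$, and all $\chi_i\cdot u^*$ are positive. Thus $\int\Psi=\int\Phi$, and we apply Lemma~\ref{lem:plane}(3) to \eqref{eq:last}.
\end{proof}

\section{Summations near the anticanonical ray}\label{sec:near}

\subsection{An equidistribution theorem}

Let $Q\in\OO_K[\lambda]$ be monic and nonconstant, with all its roots in $K$. In this subsection, exponents may also depend on $\deg Q$. Let $\Lambda:=K[\lambda]/(Q)$. Let $G$ be $\SL_2(\Lambda)$, viewed as a $K$-group with the integral structure given by $\OO_K[\lambda]/(Q)$. We write $m$ for the invariant probability measure on $[G]$, and $\|\cdot\|$ for a norm on matrices over $\Lambda\otimes K_\infty$.

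A function $F$ on $[G]$ has \emph{complexity} $L$ if $|F|\le L$, if $|F(xg)-F(x)|\le L\|g-1\|$ for $g\in G(K_\infty)$, and if $F$ is right invariant under the principal congruence subgroup of some level $\n$ with $\N\n\le L$. Let $a_\tau:=\mathrm{diag}(e^{-\tau/2d},e^{\tau/2d})\in\SL_2(K_\infty)$, and put
\begin{equation*}
  \mu_\tau(F):=\int_{(\Ad/K)^2}F(n(w_0+w_1\lambda)a_\tau)\dd w_0\dd w_1.
\end{equation*}

\begin{theorem}\label{thm:equi}
  If $F$ has complexity $L$ and $\tau\ge0$, then
  \begin{equation*}
    \mu_\tau(F)=m(F)+O(L^Ce^{-\delta\tau}).
  \end{equation*}
\end{theorem}

We use the following standard consequence of the uniform spectral gap \cite{GJ78} and the decay of matrix coefficients \cite{CHH88}; see \cite[Section 9]{Ven10}. For $F_1,F_2$ of complexity $L$ on $[\SL_2]$ and $g\in\SL_2(K_\infty)$,
\begin{equation}\label{eq:mixing}
  \int_{[\SL_2]}F_1(xg)F_2(x)\dd m(x)=m(F_1)m(F_2)+O(L^C\|g\|^{-\delta}).
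\end{equation}
The Lipschitz case follows from the smooth one by convolution.

The case $\deg Q=1$ of the theorem is the equidistribution of closed horocycles, which goes back to \cite{Sar81}. We recall its proof by Margulis' thickening argument.

\begin{lemma}\label{lem:base}
  Theorem~\ref{thm:equi} holds if $\deg Q=1$.
\end{lemma}

\begin{proof}
  Let $0<\vartheta<1$. Replace $n(w)$ by $n(w)pk$, where $k$ lies in the congruence subgroup and $p\in\SL_2(K_\infty)$ is lower triangular with $\|p-1\|\le\vartheta$. Since $\|a_\tau^{-1}pa_\tau-1\|\ll\vartheta$, this changes $F(n(w)a_\tau)$ by $O(\vartheta L)$. Average over $k$, and over $p$ with a smooth weight. Then $n(w)pk$ is distributed on $[\SL_2]$ with a density of complexity $O((L/\vartheta)^C)$. By \eqref{eq:mixing}, the total error is $\ll\vartheta L+(L/\vartheta)^Ce^{-\delta\tau}$. Take for $\vartheta$ a small power of $e^{-\tau}$.
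\end{proof}

For an ideal $J\subsetneq\Lambda$, let $G_J$ be the kernel of $G\to\SL_2(\Lambda/J)$. This homomorphism is surjective on rational points, on adelic points, and on congruence subgroups. Hence
\begin{equation*}
  E_JF(g):=\int_{[G_J]}F(zg)\dd z
\end{equation*}
is a function of complexity $O(L)$ on $[\SL_2(\Lambda/J)]$, with the same mean as $F$. If $\dim J=1$, then $G_J$ is $\SL_2$ when $J^2=J$, and the vector group $\mathfrak{sl}_2$ when $J^2=0$.

Let $\mathcal K_Y\subset[G]$ consist of the classes of all $g$ with $\|g_\infty\|\le Y$ whose finite part lies in a fixed, sufficiently large compact set. For $Y\ge1$ and $\tau\ge0$,
\begin{equation}\label{eq:cusp}
  m([G]\smallsetminus\mathcal K_Y)+\mu_\tau([G]\smallsetminus\mathcal K_Y)\ll Y^{-\delta}.
\end{equation}
To see this, note that $G$ is a semidirect product of copies of $\SL_2$ with a unipotent group, whose adelic quotient is compact. By reduction theory, a point outside $\mathcal K_Y$ has width $\ll Y^{-\delta}$ in one of these copies. The bound for $m$ follows by integrating over a Siegel set. The bound for $\mu_\tau$ is Lemma~\ref{lem:plane}(4), because the second coordinate $\ell$ has $\|\ell n(w)a_\tau\|\ge1$.

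For $\iota\in\Lambda$ and $R\ge1$, with $s\in\RR\subset K_\infty$, put
\begin{equation*}
  \Av_R^\iota F(x):=\frac1R\int_0^RF(x\,n(s\iota))\dd s.
\end{equation*}

\begin{lemma}\label{lem:ergodic}
  Let $c$ be a root of $Q$. If $F$ has complexity $L$ and $E_{(\lambda-c)}F=0$, then $\|\Av_R^{\lambda-c}F\|_{L^2(m)}\ll L^CR^{-\delta}$.
\end{lemma}

\begin{proof}
  Choose a composition series $0=J_0\subset J_1\subset\dots\subset(\lambda-c)$, and write $F$ as the sum of the functions $E_{J_{i-1}}F-E_{J_i}F$. Replacing $\Lambda$ by $\Lambda/J_{i-1}$, we may assume that $E_JF=0$ for an ideal $J=K\iota$, where $\iota=\sigma\cdot(\lambda-c)$ with $\sigma\in\Lambda$.

  For small $\vartheta\ge0$, let $z:=\mathrm{diag}((1+\vartheta\sigma)^{1/2},(1+\vartheta\sigma)^{-1/2})\in G(K_\infty)$. Then
  \begin{equation*}
    z\,n(s(\lambda-c))z^{-1}=n(s(\lambda-c))\,n(\vartheta s\iota),
  \end{equation*}
  and right translation by $z$ changes $F$ by $O(\vartheta L)$. Therefore
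  \begin{equation*}
    \langle n(s(\lambda-c))F,F\rangle=\langle n(s(\lambda-c))n(\vartheta s\iota)F,F\rangle+O(\vartheta L^2).
  \end{equation*}
  For large $s$, we average over $0\le\vartheta\le s^{-1/2}$. This bounds the left-hand side by $L\|\Av^\iota_{\sqrt s}F\|_2+O(L^2s^{-1/2})$. After expanding $\|\Av_R^{\lambda-c}F\|_2^2$, it remains to prove that
  \begin{equation}\label{eq:vertical}
    \|\Av_R^\iota F\|_2\ll L^CR^{-\delta}.
  \end{equation}

  If $J^2=J$, then $[G]=[G_J]\times[\SL_2(\Lambda/J)]$. Now \eqref{eq:vertical} follows from \eqref{eq:mixing} on the first factor.

  Suppose that $J^2=0$. Let $\vartheta$ be small, and let $k:=\left(\begin{smallmatrix}x&0\\y&1/x\end{smallmatrix}\right)$, where $(x,y)\in K_\infty^2$ lies in the ball of radius $\vartheta$ around $(1,0)$. We have
  \begin{equation*}
    \|\Av_R^\iota F\|_2\le\|k\Av_R^\iota k^{-1}F\|_2+O(\vartheta L).
  \end{equation*}
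  Let $g$ represent a point of $\mathcal K_Y$ as in the definition of this set, and let $\bar g$ be its image in $\SL_2(\Lambda/\operatorname{Ann}J)=\SL_2$. Expand $X\mapsto F((1+\iota X)g)$ into a Fourier series on $[\mathfrak{sl}_2]$, using the trace pairing. The frequencies $\Xi\in\mathfrak{sl}_2(K)$ that occur are nonzero, and their denominators divide $\n$ times a fixed ideal. Hence $\Xi':=\bar g_\infty^{-1}\Xi\bar g_\infty$ satisfies $\|\Xi'\|\gg(LY^2)^{-1}$.

  The operator $k\Av_R^\iota k^{-1}$ multiplies the coefficient of $\Xi$ by a number $\ll\min\{1,|Rp(x,y)|^{-1}\}$, where
  \begin{equation*}
    p(x,y):=\operatorname{Tr}_{K_\infty/\RR}\operatorname{tr}\left(\Xi'\begin{pmatrix}-xy&x^2\\-y^2&xy\end{pmatrix}\right).
  \end{equation*}
  This is a real quadratic form of norm $\asymp\|\Xi'\|$, so its supremum on our ball is $\gg\vartheta^2\|\Xi'\|$. A quadratic polynomial is smaller than $\epsilon$ times its supremum on a proportion $O(\epsilon^{1/2})$ of a ball. So the mean square of the multiplier over $(x,y)$ is $\ll(R\vartheta^2\|\Xi'\|)^{-1/3}$. Parseval's identity on the fibers and \eqref{eq:cusp} give
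  \begin{equation*}
    \|\Av_R^\iota F\|_2^2\ll L^2\left(\vartheta^2+Y^{-\delta}+\Bigl(\frac{LY^2}{R\vartheta^2}\Bigr)^{1/3}\right).
  \end{equation*}
  For large $R$, the choice $Y=1/\vartheta=R^{1/8}$ proves \eqref{eq:vertical}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equi}]
  We use induction on $\deg Q$. Let $\deg Q\ge2$, and let $c$ be a root. By Lemma~\ref{lem:base}, we may subtract $E_{(\lambda-c)}F$ and assume that it vanishes. Put $F_R:=\Av_R^{\lambda-c}F$. The measure $\mu_\tau$ is right invariant under $n(s(\lambda-c))$, so
  \begin{equation*}
    |\mu_\tau(F)|=|\mu_\tau(F_R)|\le\mu_\tau(|F_R|).
  \end{equation*}
  The function $|F_R|$ has complexity $O(LR^2)$.

  Let $I$ be the one-dimensional ideal generated by $Q/(\lambda-c)$. It is annihilated by $\lambda-c$, so $G_I$ commutes with $n(s(\lambda-c))$. Hence $F_R$ is $L$-Lipschitz along $G_I$, \emph{uniformly in $R$}.

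  Let $\mathcal U$ be the set of $z\in G_I(\Ad)$ with $\|z_\infty-1\|\le1/Y$ whose finite part lies in the congruence subgroup of level $\n$. Its volume is $\gg(LY)^{-C}$. If $g$ represents a point of $\mathcal K_Y$, then $g\,\mathcal Ug^{-1}\to[G_I]$ has fibers of size $O(Y^C)$. Conjugation preserves the Haar measure of $G_I(\Ad)$. So averaging over $g\,\mathcal U$ gives
  \begin{equation*}
    |F_R(g)|\ll L/Y+(LY)^CE_I|F_R|(g).
  \end{equation*}
  The induction hypothesis applies to $E_I|F_R|$. Its mean is $\|F_R\|_1$, which is bounded by Lemma~\ref{lem:ergodic}. Together with \eqref{eq:cusp}, we obtain
  \begin{equation*}
    \mu_\tau(|F_R|)\ll LY^{-\delta}+(LY)^C\bigl(R^{-\delta}+R^Ce^{-\delta\tau}\bigr).
  \end{equation*}
  Choose for $R$ a small power of $e^\tau$, and then for $Y$ a small power of $R$.
\end{proof}

\subsection{Application to the five sums}

\begin{lemma}\label{lem:near}
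  Let $u^*\in\Ch$ with $|u^*|=1$ and $\xi_1^*=0$. Then \eqref{eq:stable} holds with $\zeta=-K_\tS$, whenever $u$ is close to $u^*$, $|s|\le1$, and $\Phi$ has complexity $L$.
\end{lemma}

\begin{proof}
  Here $u^*=-K_\tS/4$. So all $\xi_i$ are $O(\kappa|u|)$, while $\tau:=-u_0$ and $u_5$ are $\gg|u|$. We may assume that $|u|$ is large.

  The condition $\eta_5\ne0$ in $N_0(\Phi;u)$ can then be dropped. Indeed, for $\vv_5=(\beta,0)$, the first coordinate of $t_u^{-1}n(w)\vv_5$ is an idele of norm $e^{u_5-\xi_5}$, so this vector is not in $\Omega_4$.

  Let $Q$ be the minimal polynomial of $\lambda\in A$. Its roots $\lambda(a_i)$ lie in $K$, and $G=\SL_2(K[\lambda])\subset\SL_2(A)$ acts on $\BB$. We have $t_u=a_\tau t'$, where $t'$ multiplies each $\vv_i$ by $e^{\xi_i/2d}$ at the infinite places. Put
  \begin{equation*}
    F(g):=e^{-\xi_1-\dots-\xi_5}\sum_{b\in\BB(K)}\Phi(t'^{-1}g^{-1}b),\qquad g\in[G].
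  \end{equation*}
  Then $N_0(\Phi;u)=\mu_\tau(F)$.

  By \eqref{eq:fiber} and Lemma~\ref{lem:plane}(1), the sum has $O(\prod_i(1+e^{\xi_i}))$ nonzero terms, uniformly in $g$. Since $t'$ commutes with $G$, it follows that $F$ has complexity $O(Le^{O(\kappa|u|)})$. For small $\kappa$, Theorem~\ref{thm:equi} gives
  \begin{equation*}
    N_0(\Phi;u)=m(F)+O(L^Ce^{-\delta|u|}).
  \end{equation*}
  Finally, $F$ depends on $u$ only through the $\xi_i$, and these do not change in the direction $-K_\tS$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We now allow any smooth complex-valued $\varphi$ supported in the unit ball.

\begin{lemma}\label{lem:derivative}
  There are classes $\zeta_1,\dots,\zeta_J$ of positive degree, with $J$ bounded in terms of $d$, such that
  \begin{equation*}
    \partial_{\zeta_1}\cdots\partial_{\zeta_J}c_\varphi(u)\ll\|\varphi\|_{C^{J+1}}e^{-\delta|u|}\qquad\text{for all }u\in\Pic_\RR.
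  \end{equation*}
  Moreover, $c_\varphi(u/z)\to\tau_H\int\varphi$ as $z\to0^+$, for almost all $u\in\Nef(\tS)$.
\end{lemma}

\begin{proof}
  For each marking, cover the compact set $\Ch\cap\{|u|=1\}$ by finitely many of the neighborhoods from Lemmas~\ref{lem:away} and~\ref{lem:near}. In the coordinates $u_i$, this cover and the exponents depend only on $d$. Let $\zeta_1,\dots,\zeta_J$ be all the directions that arise. By \eqref{eq:support} and Lemma~\ref{lem:marking}, we need only consider large $u$ such that $u/|u|$ lies in one of these neighborhoods, say the $j$-th.

  Suppose first that $\|\varphi\|_{C^2}\le1$. For $|s|\le1$, Lemma~\ref{lem:sieve} and \eqref{eq:stable} give
  \begin{equation*}
    c_\varphi(u+s\zeta_j)-c_\varphi(u)\ll_\epsilon L^{-1/4}e^{\epsilon|u|}+L^Ce^{-\delta|u|},
  \end{equation*}
  with $C$ and $\delta$ independent of $\epsilon$. We may assume that $C\ge1$. Take $L:=e^{\delta|u|/2C}$ and $\epsilon:=\delta/16C$. The right-hand side is then $O(e^{-\epsilon|u|})$.

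  We have $\partial_\zeta c_\varphi=-c_{\partial_\zeta\varphi}$, so the second derivatives of $c_\varphi$ are bounded, by Lemma~\ref{lem:upper}. Taylor's formula with $s=e^{-\epsilon|u|/2}$ gives
  \begin{equation*}
    \partial_{\zeta_j}c_\varphi(u)\ll\|\varphi\|_{C^2}e^{-\epsilon|u|/2},
  \end{equation*}
  now for every $\varphi$ by linearity. The first claim follows by applying this to $\prod_{i\ne j}\partial_{\zeta_i}\varphi$.

  Almost every nef class lies in the interior of some $\Ch$. For such a class, the second claim follows from Lemma~\ref{lem:sieve} and the last part of Lemma~\ref{lem:away}, with $L$ and $\epsilon$ chosen in the same way.
\end{proof}

Fix $\varphi$ with $\int\varphi=1$, and put $\varphi_z(u):=\varphi(u)e^{-z\deg u}$. For $\Re z>0$, termwise integration gives
\begin{equation*}
  \int c_{\varphi_z}(u)e^{-z\deg u}\dd u=\Zt(1+z).
\end{equation*}
Integrating by parts, we find
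\begin{equation*}
  z^J\,\Zt(1+z)\prod_{j=1}^J\deg\zeta_j=\int\partial_{\zeta_1}\cdots\partial_{\zeta_J}c_{\varphi_z}(u)\,e^{-z\deg u}\dd u.
\end{equation*}
On the support of the integrand, we have $-O(1)\le\deg u\le|u|$. By Lemma~\ref{lem:derivative}, the right-hand side is holomorphic for $\Re z>-\delta$, and it is $O((1+|z|)^{J+1})$ in closed vertical strips. Thus $\Zt(s)$ continues to $\Re s>1-\delta$, with polynomial growth and with no pole except possibly at $s=1$.

To determine this pole, let $z\to0^+$ and substitute $u/z$ for $u$. By \eqref{eq:support}, Lemmas~\ref{lem:upper} and~\ref{lem:derivative}, and dominated convergence,
\begin{align*}
  z^6\Zt(1+z)\int\varphi(u)e^{z\deg u}\dd u&=\int c_\varphi(u/z)e^{-\deg u}\dd u\\
  &\longrightarrow\tau_H\int_{\Nef(\tS)}e^{-\deg u}\dd u=5!\,\alpha(\tS)\tau_H.
\end{align*}
So the pole has order exactly $6$. Hence the residue of $\Zt(s)B^s/s$ at $s=1$ is $B\,P_{S,H}(\log B)$, where $P_{S,H}$ has degree $5$ and leading coefficient $c_{S,H}$.

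Finally, let $0<\vartheta<1/2$. Bound the characteristic function of $[0,1]$ from above and below by standard smooth weights that agree with it outside $[1-\vartheta,1+\vartheta]$. Their Mellin transforms are $1/s+O(\vartheta)$ near $s=1$, and $O((\vartheta|s|)^{-J-3})$ for $1/2\le\Re s\le2$. We may assume that $\delta<1$. Mellin inversion and a shift of the contour to $\Re s=1-\delta/2$ give
\begin{equation*}
  N_{U,H}(B)=B\,P_{S,H}(\log B)+O\bigl(\vartheta B(\log B)^5+\vartheta^{-J-3}B^{1-\delta/2}\bigr).
\end{equation*}
For large $B$ we take $\vartheta:=B^{-\delta/(2J+8)}$. After decreasing $\delta$, this proves Theorem~\ref{thm:main}.

\end{document}
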